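# Abrikosov Lattices in Trapped Rotating Bose–Einstein Condensates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ground states of the two-dimensional Gross–Pitaevskii (GP) functional with trap $r^s$ in the strong coupling limit. For all rotation speeds at which the vortices are numerous and their cores are small, we compute the energy with an error $o(1)$ per vortex. We also prove that, around most points of the vortex region, the zeros of the ground state converge to a triangular lattice whose spacing follows the local vortex density. The identification of the lattice uses the recent proof of its universal optimality. In the regime studied by Correggi and Rougerie we obtain two further terms of the energy and the optimal rate of convergence of the vorticity, and we correct the radius of the vortex region.

## 1. Introduction

A trapped Bose gas that rotates fast enough fills with vortices, which are observed to form a triangular lattice. GP theory should explain both their mean density and their local arrangement.

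The mean density has received most of the attention. The first critical speed and the first few vortices are described in [IM, AJR]. Far above that speed, the leading term of the vortex energy and the uniformity of the mean vorticity are established in [CY, CPRY]. In between, Sheehy and Radzihovsky [SR] predicted an inhomogeneous density, and Correggi and Rougerie [CR] analyzed this regime rigorously. In these many-vortex results the remainder is much larger than the number of vortices, which is the order at which different patterns compete.

For superconductors with uniform density, Sandier and Serfaty [SS1, SS2] reached that order and derived a Coulomb energy for infinite point configurations. Proofs that the triangular lattice minimizes it appeared in 2026 [O1, O2, MS]. Our aim is to go from the GP functional of a trapped gas all the way to the lattice.

We work with
$$\mathcal E^{\rm GP}[\Psi]=\int_{\mathbb R^2}\frac12|(\nabla-i\Omega x^\perp)\Psi|^2+\frac{U|\Psi|^2+|\Psi|^4}{\varepsilon^2},\qquad U=r^s-\tfrac12\varepsilon^2\Omega^2r^2, \tag{1.1}$$
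where $r=|x|$, $s\ge2$, $\|\Psi\|_2=1$, and $\varepsilon\Omega<\sqrt2$ if $s=2$. This is the functional of [CR] with the square completed. Its minimum is $E^{\rm GP}$, and $\Psi^{\rm GP}$ is any minimizer.

Dropping the kinetic term gives the Thomas–Fermi (TF) energy $E^{\rm TF}$ and density $\rho_\Omega=\frac12[\lambda-U]_+$. Without rotation, $\rho_0=\frac12[R^s-r^s]_+$. The first critical speed is asymptotic to $\Omega_1|\log\varepsilon|$, with $\Omega_1=\pi\rho_0(0)$.

For $\Omega=\Omega_0|\log\varepsilon|$ with $\Omega_0>\Omega_1$, the main results of [CR] are an energy expansion with remainder $O(|\log\varepsilon|^{3/2}\log|\log\varepsilon|)$ and convergence of the vorticity at the rate $|\log\varepsilon|^{-1/4}(\log|\log\varepsilon|)^{1/2}$. We improve on them as follows.

- The remainder becomes $o(|\log\varepsilon|)$, and the two new terms are explicit.
- The rate becomes $|\log\varepsilon|^{-1/2}$, and this is optimal.
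- The vortices are shown to form locally a triangular lattice.
- The expansion and the lattice structure hold throughout the vortex lattice phase, from just above the first critical speed until the cores become comparable to the spacing.

## 2. Statement of the Main Results

We call the rotation *slow* if $\Omega\le|\log\varepsilon|^6$ and *fast* otherwise. Put $\rho=\rho_0$ in the slow regime and $\rho=\rho_\Omega$ in the fast one. Define
$$\bar\rho=\max\rho,\qquad \eta^2=\frac{\varepsilon^2\Omega}{4\bar\rho},\qquad L=|\log\eta| .$$
The number $\eta$ compares the core size with the distance between vortices. Our only assumption is that, as $\varepsilon\to0$,
$$\Omega-\Omega_1|\log\varepsilon|\gg\log|\log\varepsilon|\qquad\text{and}\qquad\eta\to0. \tag{H}$$

**The mean flow.** In the slow regime let $0<\ell<\Omega/\Omega_1$ and
$$M(r)=\Omega r^2+\frac\ell2\frac{r\rho'(r)}{\rho(r)},\qquad \Phi(r)=\int_r^R\frac{\rho(t)}t\,\big(M(t)-M(r)\big)\,dt. \tag{2.1}$$
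By Lemma 3.1, $\Phi$ has a unique zero $r_\ell$ in $(0,R)$. Set $N_\ell=M(r_\ell)$ and
$$v_\ell=M(\min\{r,r_\ell\})\frac{x^\perp}{r^2},\qquad \mu_\ell=\operatorname{curl}v_\ell=\Big(2\Omega+\frac\ell2\Delta\log\rho\Big)\mathbf 1_{\{r<r_\ell\}}. \tag{2.2}$$
This flow carries $N_\ell$ vortices. Let $v_\star=v_L$ in the slow regime and $v_\star=\Omega x^\perp$ in the fast one, and put
$$\mu_\star=\operatorname{curl}v_\star,\qquad \mathcal N=\int\rho\,\mu_\star .$$
Thus $\mathcal N/2\pi$ counts the vortices with weight $\rho$. Under (H) we have $\mathcal N\to\infty$, and $\mathcal N\asymp\Omega$ when $\Omega\ge(1+c)\Omega_1|\log\varepsilon|$.

**The constants.** Let $u_0=f_0(r)e^{i\theta}$ be the radial degree-one solution of $-\Delta u=(1-|u|^2)u$. The core energy of [BBH, M] is
$$\gamma=\lim_{T\to\infty}\Big(\int_{B_T}\tfrac12|\nabla u_0|^2+\tfrac14(1-|u_0|^2)^2-\pi\log T\Big).$$
Let $H$ be the regular hexagon of unit area centred at $0$, and let $\Delta h=2\pi(\delta_0-1)$ in $H$ with Neumann conditions. Define
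$$\pi c_\triangle=\lim_{\alpha\to0}\Big(\frac12\int_{H\setminus B_\alpha}|\nabla h|^2+\pi\log\alpha\Big).$$
By reflection, $h$ is the periodic potential of the triangular lattice. Kronecker's limit formula (see [SS2]) gives $c_\triangle=-\log\frac{\sqrt3\,\Gamma(1/3)^3}{2\sqrt2\,\pi}=-1.3211\ldots$ We put
$$C_\triangle=\frac\gamma\pi+c_\triangle+\frac12\log8\pi=\frac\gamma\pi+\log\frac{8\pi^{3/2}}{\sqrt3\,\Gamma(1/3)^3}.$$
For a flow $v$ with $\mu=\operatorname{curl}v\ge0$, define
$$\mathcal J[v]=\int\frac\rho2|v-\Omega x^\perp|^2+\frac{\rho\mu}2\Big(\frac12\log\frac{\rho}{\varepsilon^2\mu}+C_\triangle\Big).$$
Finally, $\hat E$ and $g>0$ are the minimum and the minimizer of $\int\frac12|\nabla g|^2+\varepsilon^{-2}(Ug^2+g^4)$ under $\|g\|_2=1$.

**Theorem 2.1 (Ground state energy).** *Under (H),*
$$E^{\rm GP}=\hat E+\mathcal J[v_\star]+o(\mathcal N)+O(\log|\log\varepsilon|). \tag{2.3}$$
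*The last term matters only if $\mathcal N=O(\log|\log\varepsilon|)$, and in that case*
$$E^{\rm GP}=\hat E+\min\big\{\mathcal J[v_\ell]:\ N_\ell\in\mathbb N,\ |N_\ell-N_L|\le\sqrt{N_L}\big\}+o(\mathcal N). \tag{2.4}$$

When $\Omega=\Omega_0|\log\varepsilon|$, the measure $\mu_0=|\log\varepsilon|^{-1}\mu_{\ell}$ with $\ell=|\log\varepsilon|$ does not depend on $\varepsilon$. As in [CR], we write $\hat E^{\rm GP}$ and $g_0$ for $\hat E$ and $g$ at $\Omega=0$. We write $I^{\rm TF}$ for the minimum of their renormalized energy, recalled in Section 3.

**Corollary 2.1 (Explicit expansions).** *If $\Omega=\Omega_0|\log\varepsilon|$ with $\Omega_0>\Omega_1$ fixed, then*
$$E^{\rm GP}=\hat E^{\rm GP}+I^{\rm TF}|\log\varepsilon|^2+|\log\varepsilon|\int\frac{\rho\mu_0}2\Big(\frac12\log\frac{\rho}{\mu_0|\log\varepsilon|}+C_\triangle\Big)+o(|\log\varepsilon|).$$
*In the fast regime, if $\eta\to0$, then*
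$$E^{\rm GP}=E^{\rm TF}+\Omega\int\rho\Big(\frac12\log\frac{\rho}{2\varepsilon^2\Omega}+C_\triangle\Big)+o(\Omega).$$

For $x$ with $\mu_\star(x)>0$, let $\Psi_x(y)=\Psi^{\rm GP}\big(x+y\sqrt{2\pi/\mu_\star(x)}\big)$. Given $a>0$ and $0<\delta<1/4$, call $x$ *crystalline* if some rotated and translated copy $\Lambda$ of the unit-density triangular lattice has the following two properties:

- every zero of $\Psi_x$ in $B_{a+1}$ is at distance less than $\delta$ from $\Lambda$;
- $\Psi_x$ has degree one on $\partial B(p,\delta)$ for every $p\in\Lambda\cap B_a$.

**Theorem 2.2 (The Abrikosov lattice).** *Assume (H) and fix $a,\delta$. The points that are not crystalline have $\rho\mu_\star$-measure $o(\mathcal N)$.*

The last result uses the vorticity and the norm of [CR]. With $(iu,\nabla u)=\operatorname{Im}(\bar u\nabla u)$, these are
$$\mu^{\rm GP}=|\log\varepsilon|^{-1}\operatorname{curl}\Big(i\frac{\Psi^{\rm GP}}{g_0},\nabla\frac{\Psi^{\rm GP}}{g_0}\Big),\qquad \|\nu\|_\rho=\sup_{\phi\in C^1_c(B_{R-C/\Omega})}\frac{|\int\phi\,\nu|}{(\int\rho^{-1}|\nabla\phi|^2)^{1/2}+\|\nabla\phi\|_\infty}.$$

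**Theorem 2.3 (Optimal rate for the vorticity).** *If $\Omega=\Omega_0|\log\varepsilon|$ with $\Omega_0>\Omega_1$ fixed, then for small $\varepsilon$*
$$c\,|\log\varepsilon|^{-1/2}\le\|\mu^{\rm GP}-\mu_0\|_\rho\le C|\log\varepsilon|^{-1/2}.$$

*Remark 2.1 (The range of speeds).* If the first condition in (H) fails, one is in the regime of boundedly many vortices, studied for $s=2$ in [IM]. For $s>2$ the second condition means $\Omega\ll\varepsilon^{-4(s-1)/(s+2)}$, which is the giant vortex threshold of [CPRY] in the present units. For $s=2$ it means $2-\varepsilon^2\Omega^2\gg\varepsilon^2$.

*Remark 2.2 (Quoted results).* We use the ball construction of [SS1], stated in the proof of Lemma 5.1, and the following two results.

**(V) One-vortex bound** [AP]. If $\operatorname{curl}(iu_\eta,\nabla u_\eta)\to2\pi\delta_0$ in the dual of $C^{0,1}_0(B_\alpha)$, then
$$\liminf_{\eta\to0}\Big(\int_{B_\alpha}\tfrac12|\nabla u_\eta|^2+\tfrac1{4\eta^2}(1-|u_\eta|^2)^2-\pi\log\tfrac\alpha\eta\Big)\ge\gamma .$$

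**(U) Universal optimality** [O1]. Let $\Lambda\subset\mathbb R^2$ be locally finite with $\#(\Lambda\cap B_a)/|B_a|\to m>0$. Let $\Lambda_m$ be the triangular lattice of density $m$. For every centred radial Gaussian $G$,
$$\liminf_{a\to\infty}\frac1{\#(\Lambda\cap B_a)}\sum_{p\ne q\in\Lambda\cap B_a}G(p-q)\ge\sum_{p\in\Lambda_m\setminus0}G(p).$$

Result (U) is a recent computer-assisted preprint, and it enters only in Proposition 5.2. Theorem 2.3, the upper bound in (2.3), and (2.3) with $O(\mathcal N)$ in place of $o(\mathcal N)$ do not depend on it.

### 2.1 Sketch of Proofs

We blow up to the intervortex scale and subtract the mean flow, using the dual variable of an obstacle problem. What remains is a weighted integral of the energy density minus $L/2$ times the vorticity.

A local estimate bounds this quantity from below on each unit disc, uniformly in the number of vortices it contains. We can therefore pass to the limit around a random base point. The limit is a stationary point process. Writing its Coulomb energy as a superposition of Gaussian energies and applying (U) gives both the lower bound and the case of equality.

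For the upper bound we pack the vortex region with neutral hexagons. The small amount of vorticity left over is quantized at random.

### 2.2 Discussion

The splitting about an obstacle problem and the use of stationary limits come from [SS2]. A dual formulation of the mean-field problem for condensates appears in [BJOS]. Lemma 5.2 plays the role of the mass displacement theorem of [SS1]; we prove it by a duality argument suited to weights.

In Proposition 5.2, the truncation of charges follows [PS1] and the heat kernel decomposition follows [PS2]. Related equality cases were obtained for periodic configurations in [FP], and for point charges on tori in [MS]. The lowest Landau level regime, where $\eta$ is not small, is a different problem; see [ABN, DS].

Theorem 2.2 is local. It does not exclude grain boundaries, and we obtain no rate in it. We do not treat non-radial traps.

### 2.3 Plan of the Paper

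Section 3 solves the mean-field problem. Section 4 proves the upper bound. Section 5 proves the lower bound and the theorems. The Appendix contains the estimates on density profiles. We pass to subsequences freely, so that the regime is fixed and, in the slow regime, $L/\Omega$ converges.

## 3. The Mean-Field Energy

In this section the rotation is slow. We consider
$$\mathcal I_\ell[v]=\int_{B_R}\frac\rho2|v-\Omega x^\perp|^2+\frac\ell2\rho\,|\operatorname{curl}v| .$$

**Lemma 3.1 (The mean flow).** *The function $\Phi$ has exactly one zero $r_\ell$ in $(0,R)$, and $v_\ell$ is the unique minimizer of $\mathcal I_\ell$. There is a radial function $\varphi$ with $0\le\varphi\le1$, equal to $1$ exactly for $r\le r_\ell$ and vanishing at $R$, such that*
$$\rho\,(v_\ell-\Omega x^\perp)=\tfrac\ell2\nabla^\perp(\varphi\rho). \tag{3.1}$$
*Moreover:*

*(a) In $B_R$ we have $0\le\mu_\ell\le2\Omega$, $|\nabla v_\ell|\le C\Omega$, $|v_\ell-\Omega x^\perp|\le C\sqrt{\Omega\ell}$ and $|\nabla\varphi|\le C\sqrt{\Omega/\ell}$.*

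*(b) If $\ell/\Omega\to0$, then $r_\ell\to R$ and $\mu_\ell/\Omega\to2$ locally uniformly. If $\ell/\Omega\ge c$, then $\mu_\ell\ge c'\Omega$ on $B_{r_\ell}$ and $1-\varphi\ge c'(r-r_\ell)_+^2$.*

*(c) $\Omega-\Omega_1\ell\le C\Omega r_\ell^2\log(2R/r_\ell)$, and $dN_\ell/d\ell=-\rho(r_\ell)\big/\big(2\int_{r_\ell}^R\rho(t)\,dt/t\big)$.*

*Proof.* The function
$$m(r)=\frac{M'(r)}r=2\Omega-\frac{\ell s^2R^sr^{s-2}}{2(R^s-r^s)^2}$$
decreases strictly to $-\infty$. We have $\Phi<0$ wherever $m\le0$, and
$$\Phi(0)=\frac{\Omega-\Omega_1\ell}{2\pi}>0,\qquad\Phi'(r)=-r\,m(r)\int_r^R\frac{\rho(t)}t\,dt .$$
This gives the existence and uniqueness of $r_\ell$, with $m(r_\ell)>0$. Integrating $\Phi'$ over $(0,r_\ell)$ gives the first part of (c).

Define $\varphi$ by
$$\tfrac\ell2\varphi\rho(r)=\int_r^R\rho(t)\big(\Omega t-M(\min\{t,r_\ell\})/t\big)\,dt .$$
Then (3.1) holds, and $\varphi\ge0$ because $M\le\Omega r^2$. Since $\Phi(r_\ell)=0$,
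$$\tfrac\ell2(1-\varphi)\rho(r)=\int_{r_\ell}^{\max\{r,r_\ell\}}\frac{\rho(t)}t\,(M(t)-N_\ell)\,dt. \tag{3.2}$$
On $(r_\ell,R)$ the integrand is first positive and then negative, with total integral zero. So $\varphi<1$ there. For any competitor $v$, integration by parts gives
$$\mathcal I_\ell[v]-\mathcal I_\ell[v_\ell]=\int\frac\rho2|v-v_\ell|^2+\frac\ell2\int\rho\,\big(|\operatorname{curl}v|-\varphi\operatorname{curl}v\big),$$
which proves minimality and uniqueness.

The first two bounds in (a) follow from $0\le M\le\Omega r^2$ and $0\le m\le 2\Omega$ on $[0,r_\ell]$. Let $d=R-r$, so that $\rho\asymp d$. We claim that $|v_\ell-\Omega x^\perp|\le C\ell/d$. For $r\le r_\ell$ this is explicit. For $r>r_\ell$ the left side increases with $r$, so $\ell\rho/2\ge|v_\ell-\Omega x^\perp|\int_r^R\rho$, and the claim follows.

Combining the claim with the Lipschitz bound at $d\asymp\sqrt{\ell/\Omega}$ gives the third bound in (a). Hence $\varphi\le C\sqrt{\Omega/\ell}\,d$, and (3.1) gives the fourth.

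If $\ell/\Omega\to0$, then $\Phi/\Omega$ converges locally uniformly on $[0,R)$ to a positive function. This proves the first part of (b).

The construction extends continuously to $\ell/\Omega=1/\Omega_1$, where $r_\ell=0$ and still $m(0)>0$. By compactness, if $\ell/\Omega\ge c$ then $m\ge c'\Omega$ on $[0,r_\ell+c']$. Then (3.2) gives the quadratic bound near $r_\ell$, and compactness gives it elsewhere.

Finally, differentiate $\frac\ell2\rho(r_\ell)=\int_{r_\ell}^R\rho\,(\Omega t-N_\ell/t)\,dt$ in $\ell$. The terms containing $dr_\ell/d\ell$ cancel, which leaves the second part of (c). ∎

By (H) and (c), $\Omega r_L^2\to\infty$. By (b), $N_\ell\asymp\Omega r_\ell^2$.

*Remark 3.1 (Comparison with [CR]).* Let $\Omega=\Omega_0|\log\varepsilon|$, $\ell=|\log\varepsilon|$ and $F=-\Omega_0\int_r^Rt\rho\,dt$. The renormalized energy of [CR] is
$$\int\frac{|\nabla h_\nu|^2}{2\rho}+\frac\rho2|\nu|+F\nu,\qquad-\operatorname{div}(\rho^{-1}\nabla h_\nu)=\nu,\quad h_\nu|_{\partial B_R}=0 .$$
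It equals $\ell^{-2}\mathcal I_\ell[-\ell\rho^{-1}\nabla^\perp h_\nu]-\frac12\Omega_0^2\int r^2\rho$, so its minimizer is $\mu_0$.

The September 2012 version of [CR] gives the minimizer as $\ell^{-1}[m]_+$ restricted to $\{\frac12\rho+F\le0\}$. That support is too large. Indeed $m(r_\ell)>0$, and
$$\ell\,(\tfrac12\rho+F)(r_\ell)=-N_\ell\int_{r_\ell}^R\rho\,dt/t<0 .$$
The Sheehy–Radzihovsky density is thus correct inside the vortex region, but the radius of that region is a free boundary, fixed by $\Phi(r_\ell)=0$.

## 4. Energy Upper Bound

From now on we use the variable $y=\sqrt\Omega\,x$, with
$$\varrho=\rho/\bar\rho,\quad f=g/\sqrt{\bar\rho},\quad A=y^\perp,\quad S=\int\varrho\,dy=\Omega/\bar\rho,\quad D=\|\nabla\varrho\|_\infty^{-1}.$$
Write $\nabla_A=\nabla-iA$. The usual decoupling [LM] shows that $u=\Psi^{\rm GP}/g$ satisfies
$$E^{\rm GP}=\hat E+\bar\rho\,\mathcal F[u],\qquad\mathcal F[u]=\int\frac{f^2}2|\nabla_Au|^2+\frac{f^4}{4\eta^2}(1-|u|^2)^2,$$
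and that $u$ minimizes $\mathcal F$ under the constraint $\int f^2|u|^2=S$.

We fix a reference flow $v$, with $B=\operatorname{curl}v$, and a vortex region $\mathcal D$.

- In the fast regime, $v=A$, $B=2$, $\ell=L$ and $\mathcal D=\{\varrho>2L^{-2}\}$. Here $D\ge cL^3$ by Lemma A.1.
- In the slow regime, $v=v_\ell/\sqrt\Omega$ and $\mathcal D=B_{R_*}$ with $R_*=\sqrt\Omega\,r_\ell$. We allow any $\ell$ with $|\ell-L|\le L^{1/4}$ and $N_\ell\to\infty$. Here $D^2\asymp S\asymp\Omega\le CL^6$.

Put $S_*=\int_{\mathcal D}\varrho$. Then $\bar\rho S_*\asymp\mathcal N$ when $\ell=L$, and $S_*\asymp R_*^2$ in the slow regime. In that regime Lemma 3.1 also shows that $B(R_*\cdot)$ and $\varrho(R_*\cdot)$ converge, along subsequences and locally uniformly in the unit disc, to positive continuous functions.

In these units $\mathcal J/\bar\rho=I+\int\varrho\,\omega$, where
$$I=\int\frac\varrho2|v-A|^2+\frac L2\varrho B,\qquad\omega=\frac B2\Big(\frac12\log\frac{2\pi\varrho}B+\frac\gamma\pi+c_\triangle\Big).$$

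**Proposition 4.1 (Upper bound).** *We have*
$$\mathcal F[u]\le I+\int\varrho\,\omega+o(S_*)+C\log L .$$
*The last term can be omitted in the fast regime, and also when $N_\ell\in\mathbb N$. In particular $\mathcal F[u]\le CSL$.*

### 4.1 The Trial Function

Fix a small $t>0$. Choose $T$ so that $\phi=\min\{1,f_0/f_0(T)\}$ gives a vortex of energy at most $\pi\log T+\gamma+t$ in $B_T$.

A *cell* is a regular hexagon $H$, with centre $p$, such that $\int_HB=2\pi$. Solve $\Delta h=2\pi\delta_p-B$ in $H$ with Neumann conditions, and set
$$j_H=\mathbf 1_H\nabla^\perp h,\qquad\phi_H=\phi(|\cdot-p|/\eta_p),\qquad\eta_p=\eta/\sqrt{\max\{\varrho(p),t\}} .$$
Then $\operatorname{curl}j_H=2\pi\delta_p-B\mathbf 1_H$ in the whole plane.

Suppose that $B$ is bounded below on $H$ and its oscillation there tends to zero. Then $j_H$ differs by $o(1)$ from the field with constant background, both in $L^2(H)$ and uniformly near $p$. Since $|\nabla\varrho|\le1/D\to0$,
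$$\int_H\frac\varrho2\big(|\nabla\phi_H|^2+\phi_H^2|j_H|^2\big)+\frac{\varrho^2}{4\eta^2}(1-\phi_H^2)^2\le\varrho(p)\Big(\pi\log\frac{|H|^{1/2}}{\eta_p}+\pi c_\triangle+\gamma+t\Big)+o(1). \tag{4.1}$$

*Fast regime.* Tile the plane by cells and translate the tiling at random. Let $\tilde u=e^{i\Theta}\prod\phi_H$, where $\nabla\Theta=A+\sum j_H$.

*Slow regime.* Take a grid of squares of side $\sqrt{R_*}$. In each square contained in $(1-t)\mathcal D$, pack hexagons of area $2\pi/\min B$, and shrink each one about its centre until it is a cell. The remaining vorticity $\sigma=B\mathbf 1_{\mathcal D\setminus\bigcup H}$ has mass at most $CtR_*^2$.

Run along a Hilbert curve filling the square circumscribed to $\mathcal D$, and cut $\sigma$ into $k\le CtR_*^2$ consecutive pieces $\sigma_i$ of mass $2\pi$. The last piece may be lighter, but only if $N_\ell\notin\mathbb N$. The curve is $\frac12$-Hölder, so the diameters $\delta_i$ of the pieces satisfy $\sum\delta_i^2\le CR_*^2$.

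Choose independent points $q_i$ with laws $\sigma_i/2\pi$. If the last piece is lighter, its point is absent with the complementary probability. With $\mathbf b(y)=y^\perp/|y|^2$, set
$$\xi_i=\mathbf b(\cdot-q_i)-\frac1{2\pi}\mathbf b*\sigma_i,\qquad\phi_i=\min\{1,|\cdot-q_i|/\eta\}.$$
For an absent point, omit $\mathbf b(\cdot-q_i)$ and put $\phi_i=1$. Then $\mathbb E\xi_i=0$. Let
$$\tilde u=e^{i\Theta}\prod\phi_H\prod\phi_i,\qquad\nabla\Theta=v+\sum j_H+\sum\xi_i .$$

In both regimes the curl of the field defining $\Theta$ is $2\pi$ times a sum of Dirac masses. So $\tilde u$ is single-valued.

### 4.2 Evaluation of the Energy

In the fast regime, the mean of $|\nabla_A\tilde u|^2+\eta^{-2}(1-|\tilde u|^2)^2$ is at most $C_tL$ at every point. By Lemma A.2 we may therefore replace $f^2$ by $\varrho$ at a cost $o(S)$. Only $O(S)$ cells meet the support of $\varrho$. Summing (4.1) and averaging over translations gives
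$$\mathbb E\mathcal F[\tilde u]\le I+\int\varrho\,\omega+CtS+o(S).$$

In the slow regime the laws of the $q_i$ have bounded densities. Hence, pointwise,
$$\mathbb E(1-\phi_i^2)\le C\eta^2,\qquad\mathbb E|\nabla\phi_i|+|\mathbb E\,\phi_i^2\xi_i|\le C\eta,\qquad\mathbb E\big(\phi_i^2|\xi_i|^2+|\nabla\phi_i|^2\big)\le CL .$$
Expand $\mathbb E\mathcal F[\tilde u]$. By independence, the cross terms between a random vortex and anything else total $O(\eta L^C)$. Lemma A.2 replaces $f^2$ by $\varrho$ at a cost $o(1)$.

Besides $\int\frac\varrho2|v-A|^2$ and the terms (4.1), two contributions remain. The first is, by (3.1),
$$\int\varrho\,(v-A)\cdot j_H=\frac\ell2\Big(\int_H\varrho B-2\pi\varrho(p)\Big)=\frac L2\int_H\varrho B-\pi L\varrho(p)+o(1).$$
Added to (4.1), it gives $\int_H\varrho\,(\frac L2B+\omega)+t\varrho(p)+o(1)$.

The second is the self-energy of each random vortex. Its core costs $O(1)$. Within distance $2\delta_i$ of its piece, use
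$$\mathbb E\,\phi_i^2|\xi_i|^2\le\mathbb E\,\phi_i^2|\mathbf b(\cdot-q_i)|^2+C\eta .$$
Farther away, a full piece satisfies $|\xi_i|\le C\delta_i/\operatorname{dist}^2$. A full piece therefore costs at most $\frac L2\int\varrho\,\sigma_i+\pi\log\delta_i+C$. For the lighter piece use the first bound everywhere, which gives $\frac L2\int\varrho\,\sigma_i+C\log L$. By concavity, the full pieces satisfy
$$\sum(\pi\log\delta_i+C)\le Ct|\log t|R_*^2 .$$
Thus $\mathbb E\mathcal F[\tilde u]$ obeys the required bound, up to $Ct|\log t|S_*$.

In either regime, choose a realization that does at least as well as the mean. It has $|\tilde u|\le1$ and relative mass defect $O_t(\eta^2)$. Normalizing it costs $O_t(\eta^2LS)=o(S_*)$. Letting $t\to0$ proves Proposition 4.1. ∎

## 5. Energy Lower Bound and Convergence of the Vortices

### 5.1 Preliminary Steps

Write
$$e_\eta=\tfrac12|\nabla_vu|^2+\frac{(1-|u|^2)^2}{4\eta^2},\qquad j=(iu,\nabla_vu),\qquad\mu=\operatorname{curl}(j+v).$$
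These quantities are gauge invariant. Lemmas 5.1–5.3 concern any small $\eta=e^{-L}$ and any pair $(u,v)$ with
$$u\in C^1,\qquad|u|\le1+\eta^{1/4},\qquad|\nabla v|\le C .$$
By Lemma A.2 our minimizer satisfies these conditions where $\varrho\ge L^{-11}$.

**Lemma 5.1 (Vortex balls).** *Fix $p\ge1$. Let $\mathcal U$ be a disc, let $E=\int_{\mathcal U}e_\eta$, and assume $|\mathcal U|+E\le L^p$. Put $n=2+2E/L$ and $r_0=L^{-4p}$. There are disjoint closed discs $\mathcal B_i\subset\mathcal U$, with centres $a_i$, degrees $d_i$ and total radius at most $r_0$, such that*
$$\int_{\mathcal B_i}e_\eta\ge\pi|d_i|\Big(\log\frac{r_0}{n\eta}-C\Big). \tag{5.1}$$
*They cover the part of $\{|u|<1/2\}$ at distance at least $3r_0$ from $\partial\mathcal U$. For Lipschitz $\phi$ supported at distance at least $3r_0$ from $\partial\mathcal U$,*
$$\Big|\int\phi\,\mu-2\pi\sum d_i\phi(a_i)\Big|\le CL^p\Big(\max_i\operatorname{osc}_{\mathcal B_i}\phi+\eta\|\nabla\phi\|_\infty\Big). \tag{5.2}$$

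*Proof.* We quote [SS1, Proposition 2.1], a version of the construction of [J, Sa]. Suppose that the energy is at most $\eta^{-1/2}$, that $C\eta^{1/2}<r_0<1/2$, and that $2\le n\le(r_0/\eta)^{1/2}$. Then disjoint discs of total radius at most $r_0$ cover $\{|u|<1/2\}$ outside the $\eta$-neighbourhood of $\partial\mathcal U$. Either they carry energy at least $n\log(r_0/\eta)$, or (5.1) holds for each disc that avoids this neighbourhood.

The energy in that statement includes $\frac12(\operatorname{curl}v)^2$, which contributes $O(r_0^2)$ on the discs. Our choice of $n$ excludes the first alternative. We discard the discs that meet the boundary neighbourhood.

For the Jacobian estimate (5.2), compare [JS], let $\tilde u=u/\max\{|u|,1/4\}$. Its current differs from $j$ by at most $C\eta E$ in $L^1$. On the support of $\phi$, its vorticity vanishes outside the discs. That vorticity is bounded by $C(e_\eta+1)$ and has integral $2\pi d_i$ on $\mathcal B_i$. This gives (5.2). ∎

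Return to the minimizer, and let
$$e=\tfrac12|\nabla_vu|^2+\frac{\varrho}{4\eta^2}(1-|u|^2)^2 .$$
Where $\varrho\ge\varrho_-$ we have $e\ge e_{\eta'}$ with $\eta'=\eta/\sqrt{\varrho_-}$.

Fix a smooth nondecreasing $\vartheta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\theta=\vartheta(L^{10}\varrho)$ and
$$w=\vartheta(L^2\varrho)\,\varrho\quad\text{(fast)},\qquad w=\theta_1\varphi\varrho,\quad\theta_1=\big(1-\operatorname{dist}(\cdot,\{\varphi\ge\tfrac12\})\big)_+^2\quad\text{(slow)}.$$
In both cases $w=\varrho$ on $\mathcal D$.

In the slow regime let $d$ be the distance to the edge of the TF disc. Then $\varrho\asymp d/D$, $|\nabla\varphi|\le CL^{-1/2}$ and $\varphi\le CdL^{-1/2}$. It follows that in both regimes, within distance $3$ of the support of $w$,
$$\varrho\ge cL^{-5/2},\qquad|\nabla\log\varrho|\le CL^{-1/2},\qquad|\nabla w|^2\le Cw\varrho. \tag{5.3}$$

**Proposition 5.1 (Splitting).** *Let $\mathcal R=\int w\,(e-\frac L2\mu)+\frac14\int(\theta\varrho-w)\,e$. Then*
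$$\mathcal F[u]\ge I+\mathcal R+\frac{\ell-L}2\Big(\int\varrho B-\int w\mu\Big)-o(S_*). \tag{5.4}$$

*Proof.* On $\{\varrho\ge L^{-11}\}$ we have $f^2=\varrho\,(1+O(\eta^{1/3}))$. Proposition 4.1 and Lemma 3.1(a) give $\int\varrho e\le CSL$ on this set. So we may insert the factor $\theta$ in $\mathcal F$ and replace $f^2$ by $\varrho$, losing $o(S_*)$.

In the fast regime this gives $\mathcal F[u]\ge\mathcal R+\frac L2\int w\mu-o(S)$. Now
$$\frac L2\int w\mu=L\int w-\frac L2\int j\cdot\nabla^\perp w .$$
The first term is $I-o(S)$. By Cauchy–Schwarz the second is at most $CLD^{-1}(SL)^{1/2}(SL^2)^{1/2}=o(S)$.

In the slow regime let $\zeta=\frac\ell2\varphi\varrho$. By (3.1),
$$\tfrac\varrho2|\nabla_Au|^2=\tfrac\varrho2|\nabla_vu|^2+\nabla^\perp\zeta\cdot j+\tfrac\varrho2|v-A|^2|u|^2 .$$
After multiplication by $\theta$, the last term integrates to $\int\frac\varrho2|v-A|^2+o(1)$. The middle term gives
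$$\frac\ell2\int\varrho B-\int\theta\zeta\mu-\int\zeta\,\nabla^\perp\theta\cdot j .$$
Since $\zeta|\nabla\theta|\le C\sqrt L\,\varrho\,\mathbf 1_{\{\varrho\le2L^{-10}\}}$, the last integral is $O(SL^{-9})=o(1)$.

It remains to bound $\int\theta\varrho\,(e-\frac\ell2\varphi\mu)$ from below. Apply Lemma 5.1 on $\{\varrho>L^{-10}/2\}$, with $p=20$ and $\phi=(\theta-\theta_1)\varphi\varrho$. Since $\varphi\le1/2$ on the support of $\phi$,
$$\frac\ell2\int\phi\mu\le\frac32\int\phi e+o(1)\le\frac34\int(\theta-\theta_1)\varrho e+o(1).$$
The part with weight $\theta_1$ equals $\int\theta_1\varrho e-\frac\ell2\int w\mu$. Adding the two parts gives (5.4). ∎

### 5.2 The Energy in a Unit Disc

**Lemma 5.2 (Uniform local bound).** *Let $w$ be supported in $\bar B_1$, with $0\le w\le C_0$ and $|\nabla w|^2\le C_0w$. Let $E=\int_{B_2}e_\eta$. For $1\le K\le\sqrt L$,*
$$\int w\Big(e_\eta-\frac{L+K}2\mu\Big)\ge\int w|j|-CK^2-\frac CK\,\frac EL. \tag{5.5}$$
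*If $E\le L$, then also $|\int w\mu|\le CL^{-18}$.*

*Proof.* Integration by parts gives $\frac{L+K}2|\int w\mu|+\int w|j|\le\int we_\eta+CL^2$. This proves (5.5) when $E>L^5$.

Otherwise apply Lemma 5.1 with $p=6$. If $E\le L$, all degrees vanish, and (5.2) gives the last assertion.

Let $\mathcal A=\{a_i:d_i\ne0\}$, so that $\#\mathcal A\le n$. Put $k=C_1(K+\log n)$ with $C_1$ large, and $\delta=k^{-2}$.

Let $\mathfrak d(y)$ be the distance from $y$ to $\mathcal A$ when length inside the discs $\mathcal B_i$ is not counted. This function is $1$-Lipschitz and constant on each disc. Projecting a path onto the line through its endpoints shows that $\mathfrak d\ge\operatorname{dist}(\cdot,\mathcal A)-2r_0$. Define
$$\psi=\log_+\frac\delta{\mathfrak d+2r_0},\qquad X=-\nabla^\perp\psi,\qquad\psi_0=\log\frac\delta{2r_0}.$$
Then $\psi=\psi_0$ on $\mathcal A$ and $X=0$ on the discs. Comparison with the Euclidean distance to the nearest point of $\mathcal A$ gives
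$$\frac12\int w|X|^2\le\pi\sum_{\mathcal A}w(a_i)\big(\psi_0+\tfrac12\big)+Cn\delta,\qquad\int\psi^2+(1+\psi)|X|\le Cn\delta .$$

Let $O$ be the complement of the discs. Then
$$\int_Owe_\eta\ge\frac12\int_Ow|j-X|^2+\int w\,j\cdot X-\frac12\int w|X|^2-o(1).$$
Integrate by parts and use (5.2) with $\phi=w(\psi+k)$. This is effective because $\psi$ is constant on each disc. We get
$$\int w\,j\cdot X\ge2\pi(\psi_0+k)\sum d_iw(a_i)-C(k+n\delta)-\int(\psi+k)|j||\nabla w| .$$
Next write $|j|\le|j-X|+|X|$ on $O$, and note that the discs carry at most $Cr_0\sqrt E$ of $\int|j|$. This gives
$$\int(\psi+k)|j||\nabla w|+\int w|j|\le\frac12\int_Ow|j-X|^2+C(k^2+kn\delta).$$

Adding (5.1), we find that $\int we_\eta-\int w|j|$ is at least
$$\pi\sum_{\mathcal A}w(a_i)\Big\{|d_i|\Big(\log\frac{r_0}{n\eta}-C\Big)+2d_i(\psi_0+k)-\psi_0-\frac12\Big\}-C\Big(k^2+\frac nk\Big).$$
If $d_i\ge1$, the brace is at least $d_i(L+2k-\log(nk^2)-C)\ge d_i(L+K)$. If $d_i\le-1$, it is positive, hence again at least $d_i(L+K)$. Finally $k^2+n/k\le C(K^2+n/K)$, and (5.2) with $\phi=w$ gives (5.5). ∎

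Fix a smooth $\chi\ge0$ that is positive exactly on $B_1$, with $\int\chi=1$. For a field with $\operatorname{curl}j=2\pi(\sum_{p\in\Lambda}\delta_p-m)$, define
$$j^\alpha=j+\nabla^\perp\sum_{p\in\Lambda}\log_+\frac\alpha{|\cdot-p|},\qquad W(j)=\lim_{\alpha\to0}\Big(\frac12\int\chi|j^\alpha|^2+\pi\log\alpha\sum_{p\in\Lambda}\chi(p)\Big).$$

**Lemma 5.3 (Sharp local bound).** *Consider a sequence of pairs on $B_2$ with $\eta\to0$ and $\operatorname{curl}v\to2\pi m$ uniformly, where $m$ is a constant. Let $w=h\chi$, with $h\to1$ uniformly and $|\nabla h|\le C$. Assume that:*

- *$|j|$ and $e_\eta/L$ have bounded mass, and $j\rightharpoonup j_\infty$;*
- *$e_\eta/L$ does not concentrate at any point of $\partial B_1$;*
- *$\int w(e_\eta-\frac L2\mu)\to Y<\infty$.*

*Then $\mu\to2\pi\sum_{p\in\Lambda}\delta_p$ in $B_1$ for a finite set $\Lambda$. Moreover $j_\infty^\alpha\in L^2(\chi)$ and*
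$$Y\ge W(j_\infty)+\gamma\sum_{p\in\Lambda}\chi(p). \tag{5.6}$$
*If $|u|\le1/2$ on discs of radius $c\eta$ whose centres tend to $b\in B_1\setminus\Lambda$, then $c'\chi(b)$ can be added to the right side, with $c'>0$ depending only on $c$.*

*Proof.* In Lemma 5.1, $\sum|d_i|$ is bounded. Along a subsequence the centres with $d_i\ne0$ converge. Let $b_k$ be the distinct limits in $\bar B_1$, and $D_k$ the total degree converging to $b_k$. By (5.1), $b_k\in B_1$. By (5.2), $\mu\to2\pi\sum D_k\delta_{b_k}$, with error $o(1/L)$ on test functions that are constant near the $b_k$. Constants below do not depend on the small parameter $\alpha$.

*Step 1 (Flattening the weight).* Let $c_k=w(b_k)-C\alpha$, with $C$ so large that $w-c_k\asymp\alpha$ on $B(b_k,2\alpha)$. Let $w_k$ be $w-c_k$ times a smooth cut-off between the radii $\alpha$ and $2\alpha$ around $b_k$. After dilation, $w_k/\alpha$ is admissible in Lemma 5.2. Hence
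$$\int w_k\big(e_\eta-\tfrac L2\mu\big)\ge-C\alpha|\log\alpha| .$$
The remaining weight equals $c_k$ on $B(b_k,\alpha)$ and is at least $(1-C\alpha)w$ everywhere. With $O_\alpha$ the complement of these discs,
$$Y\ge\liminf\Big\{\frac{1-C\alpha}2\int_{O_\alpha}w|j|^2+\sum_kc_k\Big(\int_{B(b_k,\alpha)}e_\eta-\pi D_kL\Big)\Big\}-C\alpha|\log\alpha|. \tag{5.7}$$

*Step 2 (The cores).* Apply Lemma 5.2 at scale $\alpha$, with a weight equal to $1$ near $b_k$. It gives
$$\int_{B(b_k,\alpha)}e_\eta\ge\pi D_k\log(\alpha/\eta)-C .$$
Since $Y<\infty$ and $e_\eta\ge0$, (5.7) forces $D_k\ge0$.

If $D_k=0$, we may replace $-C$ by $0$. If $D_k=1$, we may replace it by $\gamma-C\alpha-o(1)$. To see this, choose the gauge with $v(b_k)=0$. Removing $v$ then changes the energy by at most $C\alpha(1+\int|j|)$, and (V) applies.

*Step 3 (Multiplicities).* By (5.7), $j_\infty$ is locally square integrable away from the $b_k$. It has no atoms, because its curl is a measure.

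The field $j'=j_\infty-D_k\mathbf b(\cdot-b_k)$ has circulation $O(t^2)$ on $\partial B(b_k,t)$. On a small annulus around $b_k$ with inner radius $\alpha$, therefore,
$$\int\chi|j_\infty|^2=2\pi D_k^2\chi(b_k)|\log\alpha|+\int\chi|j'|^2+O(1).$$
Insert this in (5.7) and let $\alpha\to0$. We obtain $D_k^2=D_k$, then $j'\in L^2$ near $b_k$, and then (5.6).

Under the last hypothesis, the small discs carry potential energy at least $c'$. This energy was not used, since either $b\in O_\alpha$ or $b=b_k$ with $D_k=0$. ∎

### 5.3 The Interaction Energy

**Proposition 5.2 (Stationary configurations).** *Let $(j,\Lambda)$ be stationary and ergodic, with $\operatorname{curl}j=2\pi(\nu-m)$, where $\nu=\sum_{p\in\Lambda}\delta_p$ and $m>0$. Assume that $j^\alpha\in L^2_{\rm loc}$, and that $\int_{B_1}|j|$, $\nu(B_2)^2$ and $W(j)_+$ have finite means. Then*
$$\mathbb EW(j)\ge\pi m\big(c_\triangle-\tfrac12\log m\big).$$
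*If equality holds, then $\Lambda$ is almost surely a triangular lattice of density $m$.*

*Proof.* The mean of $j$ is constant, so $\nu$ has intensity $m$. By the ergodic theorem, $\Lambda$ has density $m$ almost surely.

*Step 1 (Truncation).* For $\alpha<\delta<1$ write $j^\delta-j^\alpha=\nabla^\perp F$. Then $F\ge0$ and $\|F\|_{L^2(B_1)}\le C\delta\,\nu(B_2)$. Integration by parts gives
$$\int\chi\big(|j^\alpha|^2-|j^\delta|^2\big)=\int\chi F\operatorname{curl}(j^\alpha+j^\delta)+2\int Fj^\delta\cdot\nabla^\perp\chi+\frac12\int F^2\Delta\chi .$$
Here $\operatorname{curl}j^\alpha=2\pi(\nu*\sigma_\alpha-m)$, where $\sigma_\alpha$ is the uniform probability on $\partial B_\alpha$. Also $F\ge\log(\delta/\alpha)$ on each circle $\partial B(p,\alpha)$. Using $|\nabla\chi|^2\le C\chi$ and letting $\alpha\to0$,
$$W(j)\ge\frac{1-\delta}2\int\chi|j^\delta|^2+\pi\log\delta\sum_{p\in\Lambda}\chi(p)-C\delta\,(1+\nu(B_2))^2 .$$
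Thus $\mathbb E|j^\delta|^2\le C|\log\delta|$ for small $\delta$, and
$$\mathbb EW(j)\ge\limsup_{\delta\to0}\Big(\tfrac12\mathbb E|j^\delta|^2+\pi m\log\delta\Big).$$

*Step 2 (Heat kernel decomposition).* Let $G_t$ be the kernel of $e^{t\Delta}$, let $G_t^\delta=G_t*\sigma_\delta*\sigma_\delta$, and let
$$\Pi(G)=\mathbb E\sum_{p\in\Lambda\cap[0,1)^2}\ \sum_{q\in\Lambda\setminus\{p\}}G(q-p).$$
The spectral theorem for stationary fields and Campbell's formula give
$$\mathbb E|j^\delta|^2\ge\int_0^\infty\mathbb E\big(G_{t/2}*\operatorname{curl}j^\delta\big)^2dt=4\pi^2\int_0^\infty\big(mG_t^\delta(0)+\Pi(G_t^\delta)-m^2\big)\,dt .$$
The integrand is nonnegative. Fix $t_0>0$. For $t<t_0$, drop $\Pi$ and use
$$\int_0^{t_0}G_t^\delta(0)\,dt=\frac1{2\pi}|\log\delta|+\kappa(t_0)+o(1),$$
where $\kappa$ is a universal function. For $t>t_0$, use Fatou's lemma. This gives
$$\mathbb EW(j)\ge2\pi^2\Big\{m\kappa(t_0)-m^2t_0+\int_{t_0}^\infty\big(mG_t(0)+\Pi(G_t)-m^2\big)\,dt\Big\}.$$

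Now take the randomly translated lattice $\Lambda_m$ with its periodic, divergence-free, mean-zero field, and call its pair measure $\Pi_\triangle$. For it the computation is exact, apart from the dropped term $\int_0^{t_0}\Pi_\triangle(G_t)\,dt$, which tends to $0$ with $t_0$. Its mean energy is $\pi m(c_\triangle-\frac12\log m)$.

By (U) and Fatou's lemma, $\Pi(G_t)\ge\Pi_\triangle(G_t)$ for all $t$. Subtracting and letting $t_0\to0$,
$$\mathbb EW(j)-\pi m\big(c_\triangle-\tfrac12\log m\big)\ge2\pi^2\int_0^\infty(\Pi-\Pi_\triangle)(G_t)\,dt\ge0 .$$

*Step 3 (Equality).* If equality holds, then $\Pi(G_t)=\Pi_\triangle(G_t)$ for almost every $t$. By uniqueness of Laplace transforms, the two processes have the same distribution of pair distances.

So almost surely no two points are closer than the spacing $b$ of $\Lambda_m$, and a point has on average six neighbours at distance $b$. Six is the maximum, and it is attained only by a regular hexagon. Hence every point is surrounded by such a hexagon, and $\Lambda$ contains a triangular lattice of spacing $b$. The separation leaves no room for further points. ∎

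### 5.4 Completion of the Lower Bound

**Proposition 5.3 (The remainder).** *(i) We have*
$$\frac1L\int\theta\varrho e+\int(\theta\varrho-w)e+\int_{\mathcal D}\varrho|j|\le C(\mathcal R+CS_*).$$
*(ii) If $\mathcal R\le\int\varrho\,\omega+o(S_*)$, then $\mathcal R=\int\varrho\,\omega+o(S_*)$, and the conclusion of Theorem 2.2 holds for the reference flow.*

*Proof. Step 1 (Localization).* For $z$ within distance $1$ of the support of $w$, define
$$w_z=\frac{\chi(\cdot-z)\,w}{\varrho(z)},\qquad Y(z)=\int w_z\Big(e-\frac L2\mu\Big),\qquad T(z)=\frac1L\int_{B(z,2)}e,$$
and $k_z=-\frac12\log\min_{B(z,2)}\varrho$. Then $\int\varrho Y\,dz=\int w(e-\frac L2\mu)$.

By (5.3) we may apply Lemma 5.2 with $\eta e^{k_z}$ in place of $\eta$ and $K+k_z$ in place of $K$. For fixed $K\ge1$,
$$Y-\frac K2\int w_z\mu\ge\int w_z|j|-C(K+k_z)^2-\frac CKT. \tag{5.8}$$
Multiplying by $L/(L+K)$ gives
$$Y\ge\frac K{2L}\int w_ze+\frac12\int w_z|j|-C(K+k_z)^2-\frac CKT. \tag{5.9}$$

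We choose a set $\mathcal D_1\supset\mathcal D$ of base points. If the regime is fast, or if $\ell/\Omega\to0$, take all the above $z$.

Otherwise take $\mathcal D_1=B_{R_*+K_0}$ with $K_0$ a large constant. In this case $k_z\le C$, so (5.9) and the last assertion of Lemma 5.2 give $Y\ge-CT-L^{-10}$. For $z\notin\mathcal D_1$, Lemma 3.1(b) gives $1-w/\varrho\ge cK_0^2/L$ on $B(z,2)$. Thus the points outside $\mathcal D_1$ are paid for by half of the second term of $\mathcal R$.

In all cases,
$$\mathcal R\ge\int_{\mathcal D_1}\varrho Y+\frac18\int(\theta\varrho-w)e-o(1), \tag{5.10}$$
and
$$\int_{\mathcal D_1\setminus\mathcal D}\varrho=o(S_*),\qquad\int_{\mathcal D_1}\varrho\,(1+k_z)^4\le CS_* .$$

The choice of $\mathcal D_1$ also ensures that
$$\frac{\theta\varrho}L\le\frac{(\chi*\mathbf 1_{\mathcal D_1})\,w}L+(\theta\varrho-w).$$
Insert (5.9) in (5.10). Since $\int_{\mathcal D_1}\varrho T\le\frac CL\int\theta\varrho e$, the term $CT/K$ is absorbed when $K$ is large. This proves (i).

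*Step 2 (A stationary limit).* Assume the hypothesis of (ii). Then $\int_{\mathcal D_1}\varrho T\le CS_*$ by (i). Since $K$ in (5.9) is arbitrary, the negative part of $Y$ is uniformly integrable for the measure $\varrho\,dz/S_*$ on $\mathcal D_1$.

Choose $z$ at random with law $\varrho\mathbf 1_{\mathcal D}\,dz/S_*$. By (5.10),
$$\mathbb EY\le\mathcal R/S_*+o(1)\le\mathbb E\,\omega+o(1). \tag{5.11}$$
This law is asymptotically invariant under fixed translations, and $\operatorname{dist}(z,\partial\mathcal D)\to\infty$ in probability.

Record $Y(z)$ and $\log\varrho(z)$. Record also the translates by $z$ of $B$, $j$, $|j|$, $e/L$ and the zero set of $u$, all restricted to $\mathcal D$. We use local uniform convergence for $B$, $H^{-2}_{\rm loc}$ for the measures, and the Fell topology for closed sets. By (i) and (5.3), these random variables are tight.

By Skorokhod's theorem we may assume that they converge almost surely. The limits are a number $Y_\infty$, constants $\varrho_\infty>0$ and $B_\infty=2\pi m>0$, a field $j_\infty$, an energy measure $\tau$, and a closed set $Z$. Apart from $Y_\infty$, they are jointly stationary. In particular $\tau(\partial B_1)=0$ almost surely.

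*Step 3 (Identification).* Lemma 5.3 applies almost surely, with core parameter $\eta e^{k_z}$. By stationarity, $\operatorname{curl}j_\infty=2\pi(\sum_{p\in\Lambda}\delta_p-m)$ in the whole plane. Lemma A.2(c) supplies the last hypothesis of Lemma 5.3 at every point of $Z\cap B_1\setminus\Lambda$. Therefore
$$Y_\infty\ge W(j_\infty)+\Big(\gamma+\frac\pi2\log\varrho_\infty\Big)\sum_{p\in\Lambda}\chi(p)+c(\varrho_\infty)\sup_{Z\setminus\Lambda}\chi, \tag{5.12}$$
where $c(\varrho_\infty)>0$ and an empty supremum is $0$.

Passing to the limit in (5.8) and optimizing over $K$ gives
$$\Big(\sum_{p\in\Lambda}\chi(p)\Big)^2\le C\big(1+\log^2\varrho_\infty+|Y_\infty|+\tau(\bar B_2)\big).$$
The right side is integrable. So Proposition 5.2 applies to almost every ergodic component. With (5.12), it yields $\mathbb EY_\infty\ge\mathbb E\,\omega(B_\infty,\varrho_\infty)$.

Fatou's lemma and (5.11) give the opposite inequality. Hence $\mathcal R=\int\varrho\,\omega+o(S_*)$. Moreover, almost surely $\Lambda$ is a triangular lattice of density $m$ and $Z\subset\Lambda$.

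Since $\mu\to2\pi\sum_{p\in\Lambda}\delta_p$, Lemma 5.1 shows that the degree of $u$ around each point of $\Lambda$ is eventually one. Thus the base point is crystalline with probability tending to one. ∎

### 5.5 Proofs of the Main Results

*Proof of Theorems 2.1 and 2.2.* Take $\ell=L$. Proposition 5.3(ii) implies $\mathcal R\ge\int\varrho\,\omega-o(S_*)$. Together with Propositions 4.1 and 5.1, this gives (2.3).

If the regime is fast, or if $N_L\gg\log L$, the same propositions verify the hypothesis of Proposition 5.3(ii). This proves Theorem 2.2 in those cases.

There remains the slow case with $N_L\le C\log L$. We indicate the dependence on $\ell$ by a subscript. By Lemma 3.1(c), $-dN_\ell/d\ell\asymp1/\log L$ as long as $N_\ell\asymp N_L$. So every value within $\sqrt{N_L}$ of $N_L$ equals $N_\ell$ for an allowed $\ell$.

The bounds for $\ell=L$ give $\mathcal R_L\le C\log L$. Apply Lemma 5.1 on a disc $\{\varrho>c\}$ containing a neighbourhood of the supports of all the $w_\ell$. By Proposition 5.3(i) and Lemma 3.1(b),
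$$\sum|d_i|\le C\log L,\qquad|a_i|^2\le C\log L\quad\text{whenever }d_i\ne0 .$$
Let $n_*=\sum d_i$.

The vorticity $\mu$ depends on $\ell$ only through the negligible term $\operatorname{curl}((1-|u|^2)v)$. Also $w_\ell(0)=1$, and $|\nabla w_\ell|\le CL^{-1/2}$ for $|y|^2\le C\log L$. Therefore
$$\int w_\ell\,\mu=2\pi n_*+O(L^{-1/3}),\qquad\int\varrho B_\ell=2\pi N_\ell+O(L^{-1/3}).$$
So (5.4) becomes
$$\mathcal F[u]\ge I_\ell+\mathcal R_\ell+\pi(\ell-L)(N_\ell-n_*)-o(N_L). \tag{5.13}$$

Now $I_\ell\ge I_L$ by Lemma 3.1, $\mathcal R_\ell\ge-CN_L$ by Proposition 5.3(i), and $\mathcal F[u]\le I_L+C\log L$. The choices $N_\ell=N_L\pm1$ have $\ell-L\asymp\mp\log L$. Inserting them in (5.13) shows that $|n_*-N_L|\le C$.

We can thus choose $\ell$ with $N_\ell=n_*$. For this $\ell$ the cross term in (5.13) vanishes, and Proposition 4.1 has no logarithmic error. Proposition 5.3(ii) applies and gives $E^{\rm GP}=\hat E+\mathcal J[v_\ell]+o(\mathcal N)$. The upper bound holds for every other integer value of $N_\ell$ in the range, which proves (2.4).

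Finally $r_\ell/r_L\to1$, and $B_\ell/B_L\to1$ on the common part of the two vortex regions. So Theorem 2.2 holds with $\mu_\star$. ∎

*Proof of Corollary 2.1.* The second formula follows from (2.3) and Lemma A.2(a).

For the first, test the two profile functionals with each other's minimizer and use Lemma A.2(b). This gives $\hat E=\hat E^{\rm GP}-\frac12\Omega^2\int r^2\rho+o(1)$.

Put $\ell_0=|\log\varepsilon|$, so that $|L-\ell_0|\le C\log L$. In the original units, $v_\ell$ (in $L^\infty$) and $\int\rho\mu_\ell$ are Lipschitz in $\ell$ near $\ell_0$, with bounded constants. Minimality of $v_L$ and of $v_{\ell_0}$ gives
$$0\le\mathcal I_L[v_{\ell_0}]-\mathcal I_L[v_L]\le C(L-\ell_0)^2 .$$
The remaining part of $\mathcal J$ is $\Omega$ times a continuous function of $\ell/\Omega$. Hence $\mathcal J[v_L]=\mathcal J[v_{\ell_0}]+o(\Omega)$, and Remark 3.1 completes the proof. ∎

*Proof of Theorem 2.3.* Take $\ell=L$. Here $S_*\asymp S\asymp\Omega$ and $\mathcal R\le C\Omega$. Use Proposition 5.3(i), and integrate (5.9) with $K=1$ over all base points. This gives
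$$\int w|j|+\int(\theta\varrho-w)|j|^2\le C\Omega .$$
Note that $\varrho\ge c$ on the support of $w$, and that $\theta=1$ on the support of the test functions.

Split the integral $\int j\cdot\nabla^\perp\phi$ according to whether $w\ge\varrho/2$. In the original units we obtain
$$\Big|\int j\cdot\nabla^\perp\phi\Big|\le C\sqrt\Omega\,\Big(\|\nabla\phi\|_\infty+\Big(\int\rho^{-1}|\nabla\phi|^2\Big)^{1/2}\Big).$$
We have $(iu,\nabla u)-v_L=j+(|u|^2-1)v_L$, and the last term is negligible. Replacing $g$ by $g_0$ multiplies the current by $1+O(\varepsilon^{1/3})$. Also $|v_L-v_{\ell_0}|\le C\log L$. Dividing by $|\log\varepsilon|$ gives the upper bound.

For the lower bound, Lemma 5.1 shows that the disc $B_{r_L/2}$ contains at most $C\Omega$ centres with nonzero degree. Let $\phi$ be the distance to the union of these centres and the complement of that disc. By (5.2), $\int\phi\,\mu^{\rm GP}=o(\Omega^{-1/2})$. On the other hand, $\phi\ge c\,\Omega^{-1/2}$ on half of the disc, so $\int\phi\,\mu_0\ge c\,\Omega^{-1/2}$. Since $|\nabla\phi|\le1$ and $\rho\ge c$ on its support, smoothing $\phi$ finishes the proof. ∎

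## Appendix

**Lemma A.1 (The TF profile).** *We have $|\{\varrho>0\}|\le2S$ and $|\{0<\varrho\le t\}|\le2tS$. Any fixed neighbourhood of $\{\varrho>0\}$ has area $O(S)$. In the fast regime $D\ge cL^3$.*

*Proof.* The first two bounds hold because $\lambda-U$ is a concave function of $r^2$.

If $s=2$, or if $\varepsilon\Omega$ is bounded, then $\bar\rho\le C$ and $\|\nabla\rho\|_\infty\le C\bar\rho$. Hence $D\ge c\sqrt\Omega$ and $L\le|\log\varepsilon|$.

Suppose that $s>2$ and $\varepsilon\Omega\to\infty$. Then $U$ is minimal at $r_m\asymp(\varepsilon\Omega)^{2/(s-2)}$, and $U''\asymp\varepsilon^2\Omega^2$ for $|r-r_m|\le c\,r_m$. The support of $\rho$ is an annulus of width $b$, with $\bar\rho\asymp\varepsilon^2\Omega^2b^2$ and $\bar\rho\,r_mb\asymp1$. Thus $D\asymp b\sqrt\Omega\asymp1/\eta$. This also gives the threshold in Remark 2.1.

The bound on neighbourhoods follows because the support is a disc or an annulus of width at least $D$. ∎

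**Lemma A.2 (The GP profiles).**

*(a) $0\le\hat E-E^{\rm TF}\le C\Omega\,(LD^{-2}+\eta^2)$.*

*(b) $\|f^2-\varrho\|_\infty\le C\eta^{1/2}$ and $\|f^2-\varrho\|_1\le C\eta^{1/2}S$. In the slow regime $\int(1+|y|^2)|f^2-\varrho|\le\eta^{1/3}$, and the same bounds hold for $g_0$.*

*(c) On $\{\varrho\ge L^{-11}\}$ we have $|u|\le1+\eta^{1/4}$. Around each zero of $u$ at which $\varrho\ge c$, we have $|u|\le1/2$ on a disc of radius $c'\eta$.*

*Proof.* In the slow regime $\rho_\Omega-\rho_0=O(\varepsilon^2\Omega^2)$, which is smaller than the errors above. So we work with $\rho=\rho_\Omega$. For every probability density $\sigma$, in the original units,
$$\int(U\sigma+\sigma^2)-\varepsilon^2E^{\rm TF}=\int(\sigma-\rho)^2+\int(U-\lambda)_+\sigma. \tag{A.1}$$

Take $\sigma$ proportional to $\rho\varrho/(\varrho+\eta^2)$. Then $\|\sigma-\rho\|_\infty\le C\eta^2\bar\rho$. By Lemma A.1, the kinetic energy of $\sqrt\sigma$ is at most $C\Omega L/D^2$. This proves (a).

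It follows that (A.1) is $O(\bar\rho\eta)$ for $\sigma=g^2$. The chemical potential $\lambda'=\varepsilon^2\hat E+\int g^4$ therefore equals $\lambda+O(\bar\rho\eta^{1/2})$. In the variable $y$,
$$-\Delta f=\eta^{-2}(a-f^2)f,\qquad a=\frac{\lambda'-U}{2\bar\rho},\qquad a_+=\varrho+O(\eta^{1/2}).$$

Fix a disc of radius $\eta^{1/2}$ centred at $y_0$. On it, $V=f^2-\sup a_+$ satisfies $\Delta V\ge2\eta^{-2}V^2$ wherever $V>0$. Comparison with $C\eta^3(\eta-|y-y_0|^2)^{-2}$ gives $V(y_0)\le C\eta$.

For the lower bound, let $\phi_1$ be the first Dirichlet eigenfunction of the disc, with $\phi_1(y_0)=1$. At a minimum point of $f/\phi_1$ the equation gives $f^2\ge\inf a-C\eta$. Hence the same inequality holds at $y_0$.

This proves the uniform bound in (b). The $L^1$ bound follows because $f^2$ and $\varrho$ have the same mass. The weighted bound follows from the last term of (A.1). The proof for $g_0$ is identical.

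Proposition 4.1 uses only (b), and it shows that (A.1) is also $O(\bar\rho\eta)$ for $\sigma=|\Psi^{\rm GP}|^2$. So $\psi=\Psi^{\rm GP}/\sqrt{\bar\rho}$ solves
$$-\nabla_A^2\psi=\eta^{-2}(a-|\psi|^2)\psi,\qquad\text{again with } a_+=\varrho+O(\eta^{1/2}).$$
The upper barrier applies to $|\psi|^2$ and gives $|\psi|^2\le\varrho+C\eta^{1/2}$. Elliptic estimates on discs of radius $\eta$, in a local gauge, then give $|\nabla_A\psi|\le C/\eta$ on $\{\varrho\ge c\}$. Both assertions of (c) follow. ∎
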